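# The disk is a rotation set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the closed unit disk is the rotation set of a homeomorphism of the two-torus, and that the same holds for a generic convex body. Among convex bodies with $C^2$ boundary of positive curvature, we determine exactly which ones are rotation sets.

## 1. Introduction

Let $f:\mathbb R^2\to\mathbb R^2$ lift a torus homeomorphism homotopic to the identity. Its *rotation set* $\rho(f)$ is the set of limits of sequences $(f^{n_i}(x_i)-x_i)/n_i$ with $n_i\to\infty$. It is compact and convex [MZ]. When it has interior, that is, when it is a *convex body*, much is known about the dynamics [AZ, GT, LT]. Little has been known about which convex bodies occur.

- Kwapisz realized all polygons with rational vertices [K1], and a body with infinitely many extreme points [K2].
- Boyland, de Carvalho and Hall [BCH] found further examples with countably many extreme points; see also [PBC].
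- Le Calvez and Tal [LT] found the only known obstruction: the boundary contains no segment of irrational slope with a rational point in its interior.

It has been open whether a rotation set can have uncountably many extreme points, and in particular whether it can be a round disk [GT, PBC]. We prove the following. Vertical lines count as having rational slope.

**Theorem A.** *The closed unit disk is a rotation set.*

**Theorem B.** *A convex body $K$ with $C^2$ boundary of positive curvature is a rotation set if and only if the tangent at every point of $\partial K\cap\mathbb Q^2$ has rational slope.*

**Theorem C.** *Rotation sets form a residual subset of the space of convex bodies with the Hausdorff metric.*

**Theorem D.** *If $\rho(f)$ has interior, then every rational point of $\partial\rho(f)$ lies on a supporting line of rational slope.*

Thus every disk with rational center is a rotation set, while the disk with center $(1,\sqrt2)$ and radius $\sqrt3$ is not. Theorem D gives the necessity in Theorem B and, for convex bodies, contains the obstruction of [LT].

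García-Sassi and Tal [GT] showed that every rotation set with interior is realized by an area-preserving, topologically mixing homeomorphism. So our examples can be taken with these properties. We do not obtain diffeomorphisms.

**Method.** We construct flows on $\mathbb T^3$ whose rotation sets approach $K$ from inside. Each side of an approximating polygon is represented by a surface that orbits cannot cross backwards. Neighboring surfaces meet along curves that realize the vertices. The flow follows these curves except near triple points, and only there must it be changed later. We place the triple points so that the later changes have a small effect on the return map.

Dual descriptions of flows by cohomology classes go back to Schwartzman and Fried. Inverse limits were used to realize rotation sets in [BCH].

The constructions use two classical results.

- **Brown's theorem** [Br]. If a self-map of a compact metric space is a uniform limit of homeomorphisms, its inverse limit is homeomorphic to the space.
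- **Khinchin's flatness theorem** [Ba, Ch. VII]. There is $w_0$ such that a convex body in dimension at most three with no integer point has width at most $w_0$ in some nonzero integer direction.

## 2. Systems and their limits

Write points of $\mathbb R^3$ as $(x,t)$ with $x\in\mathbb R^2$. A covector $\chi$ is also viewed as the affine function $\chi(x)=\chi(x,1)$. Define the vector $\alpha\times\beta$ by $\gamma(\alpha\times\beta)=\det(\alpha,\beta,\gamma)$. A vector is *forward* if it is zero or has positive $t$-component. A smooth function $F$ has *class* $\chi$ if $F-\chi$ is $\mathbb Z^3$-periodic. We identify periodic objects with objects on $\mathbb T^3$.

A *convex cycle* is a finite cyclically ordered list of covectors in which every cyclically ordered triple has nonnegative determinant. Supporting functions of a convex polygon, in counterclockwise order, form one. By multilinearity, convexity is preserved by:

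- deleting a term;
- inserting between two consecutive terms a nonnegative combination of them;
- replacing a block of consecutive terms by a nonnegative combination of them.

Each index cycle will come with a family of *short* intervals. This family is closed under taking subintervals, and each member has less than a third of the terms. Two indices $i<j$ in a short interval are *near*. A triple is *tight* if at least two of its pairs are near.

Fix a closed disk $\Delta\subset\mathbb R^2$. A **system** $\mathcal S$ consists of a cycle of smooth functions $F_k$ with integer classes $\chi_k$, a smooth vector field $X$ on $\mathbb T^3$, and a compact set $B\subset\mathbb T^3$, such that:

- **(S1)** At each point, $(dF_k)$ is a convex cycle of covectors that are nonnegative on $\Delta$.
- **(S2)** $dt(X)=1$ and $dF_k(X)\ge0$ for all $k$.
- **(S3)** For near $i<j$, the vector $dF_i\times dF_j$ is forward. Outside $B$ it is a multiple of $X$.
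- **(S4)** All critical values of the $F_k$ are integers.

The *polygon* of $\mathcal S$ is $Q=\{x:\chi_k(x)\ge0\text{ for all }k\}$. A *corner* is the common zero in $\mathbb R^2$ of two independent classes with near indices.

The system has *size* $\delta$ if $B\subset\mathbb T^2\times(-1,0)$ and the flow projects $B$ forward into a union of disjoint open disks in $\{t=0\}$, each of lifted diameter at most $\delta$. A system $\mathcal S'$ *refines* $\mathcal S$ if $X'=X$ outside $B$.

**Proposition 1.** *Let $K$ be a convex body. Suppose that $\mathcal S_{n+1}$ refines $\mathcal S_n$, that $\mathcal S_n$ has size $2^{-n}$ and polygon $Q_n\subset K$, and that every extreme point of $K$ is a limit of corners $p_n$ of $\mathcal S_n$. Then $K$ is a rotation set.*

*Proof.* Let $f_n:\mathbb R^2\to\mathbb R^2$ be the map from $t=-1$ to $t=0$ along $X_n$. The flow tubes over the disks contain $B_n$. Their complement, and hence each tube, stays invariant if $X_n$ is changed only in $B_n$, keeping $dt(X_n)=1$. Such a change therefore moves $f_n$ by at most $2^{-n}$. So $f_n$ converges uniformly to a continuous map $f$. Define $\rho(f)$ by the same formula as before.

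*Upper bound.* Let $\chi\ge0$ on $K$. Since $\chi\ge0$ on $Q_n$, we can write $\chi=\sum\lambda_k\chi_k$ with $\lambda_k\ge0$. The function $U=\sum\lambda_kF_k$ is nondecreasing along $X_n$ and in all directions of the cone over $\Delta$.

Choose $g\in\mathbb Z^3$ with $g+[-1,1]^3$ in this cone. The oscillation of $U$ on the unit cube is at most $\chi(g)$. So the oscillation of $U-\chi$ is at most some $C$ independent of $n$, and
$$\chi(f_n^N(x)-x,\,N)\ge-C\qquad(N\ge0).$$
This passes to the limit, giving $\rho(f)\subset K$.

*Lower bound.* Let $p_n$ be the corner of a near pair $i<j$. A regular level set of the surjection $(F_i,F_j):\mathbb T^3\to\mathbb T^2$ contains a closed curve. This curve is directed by $dF_i\times dF_j$, and its homology class is proportional to $(p_n,1)$. By (S3), we can make it an orbit by changing $X_n$ only in $B_n$.

The resulting return maps still converge to $f$. A weak limit of the measures on these periodic orbits is an $f$-invariant measure with mean displacement $\lim p_n$. Thus the convex hull of $\rho(f)$ is $K$.

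*Invertibility.* By Brown's theorem, the inverse limit $Y$ of the torus map induced by $f$ is a torus. The projection $\pi:Y\to\mathbb T^2$ is onto. By continuity of Čech cohomology it induces an isomorphism on $H^1(\,\cdot\,;\mathbb Z)$. Identify $Y$ with $\mathbb T^2$ so that $\pi$ is homotopic to the identity.

The shift homeomorphism of $Y$ is then homotopic to the identity. It has a lift $\hat f$ semiconjugate to $f$ by a surjection at bounded distance from the identity. Hence $\rho(\hat f)=\rho(f)$. This set is convex by [MZ], so it equals $K$. ∎

## 3. Refining a system

Fix a system $\mathcal S$. A **draft** is a new cycle of smooth functions $\Phi_l$, with integer classes and its own short intervals, such that:

- at each point, $(d\Phi_l)$ is a convex cycle of nonnegative combinations of the $dF_k$;
- for near $i<j$, the vector $d\Phi_i\times d\Phi_j$ is forward, and outside $B$ it is a multiple of $X$.

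Put $S_l=\{\Phi_l\in\mathbb Z\}\subset\mathbb T^3$. The sets $S_i\cap S_j$ with $i,j$ near are the *rays*.

**Lemma 2.** *Let $\Phi$ be a draft with classes $\chi_l$. Suppose we are given finitely many index sets $A_v$, each containing a tight triple, and disjoint arcs $I_v\subset\mathbb T^3$, each a graph over an interval $[t_v,0]$ with $-1<t_v\le0$. Assume:*

*(a) For $l\in A_v$ we have $I_v\subset S_l$, and these $d\Phi_l$ are pairwise independent along $I_v$.*

*(b) A ray $S_i\cap S_j$ meets $I_v$ only if $i,j\in A_v$.*

*(c) Each tight triple $i<j<k$ lies in $A_v$ for exactly $\det(\chi_i,\chi_j,\chi_k)$ values of $v$.*

*(d) There are drafts converging to $\Phi$ in $C^1$, and corresponding points $e_v$ with $t(e_v)<0$ converging to the initial points of the $I_v$, with this property: at $e_v$ the functions indexed by $A_v$ take integer values, and any three have independent differentials.*

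*Then, for every $\delta>0$, $\mathcal S$ has a refinement of size $\delta$ with the classes and short intervals of $\Phi$.*

*Proof.* For each $v$ choose a near pair $i_v<j_v$ in $A_v$ with no index of $A_v$ between them. Then $(\Phi_{i_v},\Phi_{j_v},t)$ are coordinates near $I_v$. In these coordinates take a thin solid cylinder $T_v$ around $I_v$, over $[t_v-\tau,0]$ with $t_v-\tau>-1$. Choosing first its radius and then $\tau$ small, we arrange that:

- the $T_v$ are disjoint, and their top disks have diameter less than $\delta$;
- $T_v$ misses $S_l$ for $i_v<l<j_v$, and misses every ray whose pair is not contained in $A_v$;
- no ray meets the lateral boundary of $T_v$.

The second property follows from (b). For the third, note that by (a) the remaining rays coincide with $I_v$ in the part of $T_v$ over $[t_v,0]$.

These properties persist under $C^1$-small perturbation. Replace $\Phi$ by a draft from (d), with $e_v\in\operatorname{int}T_v$. By Sard's theorem, add small constants so that $0$ is a regular value of every map $\mathbb T^3\to\mathbb T^m$ formed by $m\le4$ of the functions. In particular, no four of the surfaces meet.

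A tight triple defines a map $\mathbb T^3\to\mathbb T^3$ with nonnegative Jacobian and degree $\det(\chi_i,\chi_j,\chi_k)$. It therefore has exactly that many triple points. By (c), they are the ones near the $e_v$. Let $B'$ be a union of small closed balls around these points, inside the interiors of the $T_v$.

Consider the rays with $\operatorname{int}B'$ removed, and the lateral boundaries of the $T_v$. These compact sets are pairwise disjoint. Each comes with a near pair $i<j$, and misses $S_l$ for $i<l<j$. Near each of them, normalize $d\Phi_i\times d\Phi_j$ to a field $R$ with $dt(R)=1$. Convexity gives $d\Phi_l(R)\ge0$ unless $i<l<j$. Moreover, $R=X$ outside $B$.

Interpolate convexly between $X$ and these fields $R$, in disjoint neighborhoods whose closures still miss the intermediate surfaces $S_l$. We obtain a field $X'$ that equals $R$ near each compact set and equals $X$ outside $B$. It is tangent to the lateral boundaries, so it carries $B'$ into the top disks.

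Finally put $F'_l=\psi\circ\Phi_l$. Here $\psi$ is smooth, $\psi(s+1)=\psi(s)+1$, $\psi'>0$ on a small neighborhood of $\mathbb Z$, and $\psi$ is integer-valued elsewhere. Then (S1) holds. If the neighborhood is small enough, (S2), (S3) and (S4) hold too. ∎

### Finding the arcs

Let $A$ be a set of at least three indices. Call a point *free* if any three of the $d\Phi_l$, $l\in A$, are independent there.

Let $g=(g_1,g_2)$ be a pair of functions with $dg_1\times dg_2$ forward. Call a point *nondegenerate* if $dg_1,dg_2$ are independent there and the $d\Phi_l$, $l\in A$, are pairwise independent there. We say that $g$ is a *guide* for $A$ if, at every nondegenerate point that is not free, these $d\Phi_l$ lie in the span of $dg_1,dg_2$.

A point $p$ with $t(p)=n\in\mathbb Z$ is *good* if it is the endpoint of a level arc $\Gamma$ of the guide that is a graph over $[n-1,n]$, consists of nondegenerate points, and contains a free point. This is an open condition on $p$ in its $t$-slice.

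Let $t_*$ be the supremum of the times of free points of $\Gamma$. The *tail* $I(p)$ is the part of $\Gamma$ over $[t_*,n]$. We have $t_*>n-1$, and the $\Phi_l$, $l\in A$, are constant on $I(p)$. The initial point of $I(p)$ is a limit of free points of $\Gamma$ with $t<n$. Tails will be the arcs of Lemma 2.

We use two elementary facts.

**(L)** Suppose the classes of $g_1,g_2$ have a cross product with positive $t$-component. Then every regular level set of $g$ contains a graph $\Gamma(t)$, $t\in\mathbb R$, at bounded distance from a line in that direction. Indeed, $g$ is proper and onto on each $t$-slice, and $t$ is strictly monotone on regular level curves.

**(T)** Suppose a smooth family of maps $\mathbb R^3\to\mathbb R^4$ is a submersion in the parameter at every point. Then, for almost every parameter, the image misses a given countable set. Indeed, the preimage of a point has dimension one less than the parameter space.

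## 4. Proof of Theorem A

We use cycles divided into consecutive triples. An interval is short if it lies in one triple. The classes $(\alpha,\mu,\beta)$ of each triple will satisfy
$$\det(\alpha,\mu,\beta)=1,\qquad \mu^2-2\alpha\beta=|x|^2-t^2. \tag{1}$$
Thus $\alpha,\beta$ define the tangents at the ends of an arc of the unit circle, and $\mu$ defines its chord. The arcs partition the circle, and $Q$ is the inscribed polygon.

Start with $(t-x_1,\ t-x_1-x_2,\ t-x_2)$ and its three rotations by right angles. Take the $F_k$ linear, $X=\partial_t$, $B=\mathbb T^3$, and $\Delta$ a small disk about the origin.

Given such a system, replace each triple of functions $(F_\alpha,F_\mu,F_\beta)$ by its images under
$$
\begin{pmatrix}1&0&0\\2&1&0\\2&2&1\end{pmatrix},\qquad
\begin{pmatrix}2&2&1\\2&3&2\\1&2&2\end{pmatrix},\qquad
\begin{pmatrix}1&2&2\\0&1&2\\0&0&1\end{pmatrix}.
$$
These preserve (1) and divide each arc into three, as in Berggren's tree of Pythagorean triples.

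The new cycle of differentials is convex, since it arises as follows. Insert $(2,1,0)$ and $(0,1,1)$, and delete $(0,1,0)$. Insert $(2,2,1)$, $(2,3,2)$ and $(0,1,2)$, and delete $(0,1,1)$. Insert $(1,2,2)$, and duplicate the two new tangents. All $2\times2$ minors of the three matrices are nonnegative, so we have a draft $\Phi$.

Let the $A_v$ be the new triples. Use the guide $(F_\alpha,F_\mu)$ for the first two matrices, and $(F_\mu,F_\beta)$ for the third. The minors in the corresponding two columns are positive. By (S3), every regular point of the guide is therefore nondegenerate. A point is free exactly when $dF_\alpha,dF_\mu,dF_\beta$ are independent, so these pairs are indeed guides.

Along a curve given by (L), the third old function is unbounded, so the curve has free points. Hence each $A_v$ has a nonempty open set of good points.

Choose good points $p_v$, put $I_v=I(p_v)$, and subtract $\Phi_l(p_v)$ from $\Phi_l$ for $l\in A_v$. Then (a) and (c) hold. Subtracting instead the values at free points near the start of $I_v$ gives (d).

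For $v\ne v'$ and distinct $l,l'\in A_{v'}$, apply (T) to
$$z\mapsto\big(\Phi_l(z)-\Phi_l(p_{v'}),\ \Phi_{l'}(z)-\Phi_{l'}(p_{v'}),\ g_v(z)-g_v(p_v)\big),$$
where $g_v$ is the guide of $A_v$. For almost every choice of the points, these maps miss $\mathbb Z^2\times\{0\}$. This gives (b) and the disjointness of the $I_v$.

Lemma 2 now yields successive refinements of size $2^{-n}$. Every nested sequence of arcs of the circle shrinks to a point. Otherwise the normalized triples would converge to an independent triple, and determinant one would bound the integer classes, leaving only finitely many arcs. So every point of the circle is a limit of corners, and Proposition 1 applies. ∎

## 5. Realization in Theorems B and C

Let $Q$ be a rational polygon with $\Delta\subset Q\subset K$. Call its vertices on $\partial K$ *marked*. List one integer covector for each side, nonnegative on $Q$. At each marked vertex insert two copies of an integer covector, nonnegative on $K$, that defines the tangent. Cutting the cycle between the two copies divides it into *runs*. If there is no marked vertex, the whole cycle is one run.

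This cycle is a *frame for $K$ with overlap $d$* if it has more than $60d$ terms, and at each point of $K$ at most $d$ terms are $\le0$. Its short intervals are those with at most $20d$ terms that lie in a run.

**Proposition 3.** *Let $K$ have $C^2$ boundary of positive curvature, with tangents of rational slope at its rational boundary points. Let the classes of $\mathcal S$ form a frame for $K$. For every $\delta>0$ there is a refinement of size $\delta$ whose classes form a frame for $K$, with polygon within $\delta$ of $K$.*

The proof takes six steps. We choose $\varepsilon$ small depending on $\mathcal S$, and then $\eta=2\pi/3n$ small depending on everything else. Constants $c,C$ depend only on $K$, while $C_{\mathcal S}$ may also depend on $\mathcal S$. None depends on $\varepsilon$ or $\eta$.

### Step 1. A fine polygon

Let $h$ be the support function of $K$. Put $r=h+h''>0$, $\kappa=10\max r$, and
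$$\tau_\theta=h(\theta)t-\langle x,(\cos\theta,\sin\theta)\rangle,\qquad \xi_\theta=\varepsilon\eta^{-2}(\tau_\theta-\kappa\eta^2t).$$
If $x\in K$ and $\xi_\theta(x)\le0$, then $x$ is within $C\eta$ of the contact point of $\tau_\theta$. For a given $x$ this happens for at most $D_0-4$ angles in $\eta\mathbb Z$, where $D_0$ depends only on $K$. Put $D=20D_0$ and $W=100D$.

At the angle $\theta$ use the basis
$$u_1=\varepsilon\eta^{-2}\tau_\theta,\qquad u_2=\varepsilon\eta^{-1}\partial_\theta\tau_\theta,\qquad u_3=\varepsilon t,$$
the norm $\|w\|_\theta=\max|u_i(w)|$, and its dual norm. Taylor's formula gives, as $\eta\to0$,
$$\xi_{\theta+s\eta}=(1,\ s,\ rs^2/2-\kappa)+o(1), \tag{2}$$
uniformly in $\theta$ and for bounded $s$.

A bound $\|w\|_\theta\le C$ gives $|t(w)|\le C/\varepsilon$ and makes $\tau_\theta(w)$ and $\partial_\theta\tau_\theta(w)$ tend to zero. For fixed $\varepsilon$, only finitely many integer vectors are candidates. So, for small $\eta$:

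**(R)** A nonzero integer vector with $\|w\|_\theta\le C$ is a multiple of $(x,1)$, where $x$ is a rational point of $\partial K$ with denominator at most $C/\varepsilon$, close to the contact point of $\tau_\theta$.

By (2), choose $C_0$ such that $\|w\|_\theta\le C_0$ whenever $|\xi_{\theta+s\eta}(w)|\le w_0$ for $s=0,1,2$. Mark all rational points of $\partial K$ with denominator at most $C_0/\varepsilon$. These include the old marked points. Represent each by its primitive integer vector $E$ with $t(E)>0$.

Fix a large constant $C_1>w_0$. Retain the $\xi_\theta$, $\theta\in\eta\mathbb Z$, with $\xi_\theta(E)\ge C_1$ for every marked $E$. Discard at most two more at one end of each remaining interval, so that it splits into consecutive triples.

We describe what happens just after a marked point $E$; the other side is symmetric. Let $\theta$ be the first retained angle, and let $\theta-s_0\eta$ be the normal angle at $E$. Then
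$$\xi_{\theta+s\eta}(E)=\varepsilon\,t(E)\big(r(s_0+s)^2/2-\kappa+o(1)\big).$$
Hence $s_0\le C/\sqrt\varepsilon$. Since $\varepsilon t(E)\le C_0$, choosing $C_1$ large makes $s_0$ as large as we wish. In particular, the first $W$ retained covectors take values in $[C_1,2C_1]$ on $E$.

Add two *rigid* covectors. The first, $\zeta_0$, is the primitive integer tangent covector at $E$. This is where the hypothesis on tangents is used. The second, $\zeta_1$, completes it to a basis of the integer covectors vanishing on $E$, and is positive on $\Delta$. We require its line to meet $\{\xi_\theta=0\}$ within $o(\eta)$ of the point $\xi_\theta=\xi_{\theta-\eta}=0$.

This is possible. The candidates $\zeta_1+m\zeta_0$ make angles asymptotic to a constant times $1/m$ with the tangent, and the required angle is of order $s_0\eta$. Consecutive candidates therefore meet that side $O(s_0^2\eta^2)=o(\eta)$ apart, for fixed $\varepsilon$.

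In the basis $(u_i)$, the direction of $\zeta_0$ is $(1,-s_0,rs_0^2/2)+o(1)$. Also, $\zeta_1$ annihilates $(rs_0^2/2,\,rs_0,\,1)+o(1)$ and $(\kappa,\,r/2,\,1)+o(1)$. For large $s_0$, the directions of $\zeta_0,\zeta_1$ are therefore close to
$$(0,0,1)\quad\text{and}\quad(0,-1,r/2). \tag{3}$$
Their dual norms tend to zero with $\eta$.

The retained and rigid covectors form the *fine cycle* $(\xi_a)$. It consists of the sides of a polygon $P$, with doubled tangents at the marked points. A *window* is a set of at most $W$ consecutive terms of a run.

By (2) and (3), the norms $\|\cdot\|_\theta$ in a window are uniformly comparable. We write $\|\cdot\|$ for any of them, and use it to measure distances unless stated otherwise. Any three terms of a window, normalized and taken in order, have determinant at least $c$ in the basis $(u_i)$.

### Step 2. The new frame

Each triple of retained covectors has an integer combination $\chi_l$ with coefficients in $[1,2]$. Otherwise the flatness theorem gives an integer $w\ne0$ with $\sum|\xi_a(w)|\le w_0$ over the triple. By (R), $w$ is a multiple of a marked $E$, contradicting $C_1>w_0$.

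For the $2D$ triples next to a marked $E$, on either side, we choose $\chi_l$ instead with $\chi_l(E)=1$ and coefficients in $[c,C]$. Consider the triangle
$$\Big\{\chi=\sum\lambda_a\xi_a:\ \chi(E)=1,\ \lambda_a\xi_a(E)\ge\tfrac14\Big\}.$$
If it had no integer point, flatness in its plane would give an integer $w$, not parallel to $E$, on which it has width at most $w_0$. Subtracting an integer multiple of $E$, we would get $\|w\|\le C$. This contradicts (R).

Call these indices $l$ *flexible*. The new cycle consists of the flexible $\chi_l$ and the rigid covectors. We say that new indices lie in a window if their fine terms do.

In the coordinates $(a,b)=(u_1,u_2)/\varepsilon$ on $\{t=1\}$, the body $K$ converges to $\{a\ge b^2/2r\}$. The lines of $\xi_{\theta+s\eta}$ and $\xi_{\theta+s'\eta}$ meet near
$$\big(\kappa+rss'/2,\ -r(s+s')/2\big),$$
which is interior when $|s-s'|\le5$. For $s=0,1,2$, the line of $\zeta_1$ meets that of $\xi_{\theta+s\eta}$ near $(\kappa-rs/2-rs^2/2,\ r/2)$, also an interior point.

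The unmarked vertices of $P$ and of the new polygon are convex combinations of such points, so they lie in $\operatorname{int}K$. Thus the new cycle is a frame with overlap $D_0$. Its polygon tends to $K$ as $\eta\to0$.

### Step 3. Functions for the fine cycle

We use corner cutting and total positivity, as in spline theory, to construct functions $G_a=\sum_kN_{ak}F_k$ of class $\xi_a$ such that:

1. $(dG_a)$ is everywhere a convex cycle.
2. The rows of $N$ in any window are supported in one old short interval, and all minors of this submatrix are nonnegative.
3. In a window at the end of a run, all the $G_a$ are linear combinations of three functions.

To *cut by a point* $x$, delete the terms negative at $x$, after inserting on each side of them the nonnegative combination of consecutive terms that vanishes at $x$. This replaces the polygon by its convex hull with $x$. Perform the same operations on the functions.

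We cut by all vertices of $P$, inserting the required terms and deleting superfluous ones. This gives property 1. Regard cycles as periodic sequences indexed by $\mathbb Z$. Insertions and deletions then have totally nonnegative matrices, and so does their product. It remains to choose the order of the cuts.

Let $P^-$ be obtained from $P$ by omitting the $W$ vertices on each side of every marked vertex. It contains the old polygon $Q$. Let $d$ be the old overlap, and let $J(x)$ be the interval of old indices negative at $x$.

Among the vertices of $P^-$ outside $Q$, choose a maximal family whose intervals $J(x)$ are at mutual distance greater than $d$. Cut by these vertices first, and insert the two sides of $P^-$ through each. These sides and the old tangent terms survive all other cuts by vertices of $P^-$. So those cuts never combine terms lying on opposite sides of them.

Every old side is negative at some vertex of $P^-$. By maximality, every old index is within $2d+1$ of a chosen interval. By compactness, sufficiently close points of $K$ have their intervals $J(x)$ inside a common interval of $d$ terms. For small $\eta$, at most one chosen vertex therefore occurs along $W+3$ consecutive sides of $P^-$. Such sides involve at most
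$$3d+2(4d+2)+2<20d$$
consecutive old indices. Sides in one new run involve only one old run.

Finally insert the new tangents and cut by the omitted vertices. At each end of a run, this uses only the tangent, the chord that replaced the omitted vertices, and the next side. This proves properties 2 and 3.

For three terms $a<b<c$ of a window, define $y_{abc}:\mathbb R^3\to\mathbb R^3$ by $\xi_i\circ y_{abc}=G_i$ for $i=a,b,c$. For flexible $l$, let $y_l$ be the map given by its triple. In an end window all these maps coincide, and we use that common map as $y_l$ for rigid $l$. Each $y_l-\mathrm{id}$ is periodic. We claim that
$$|y_l-\mathrm{id}|\le M,\qquad \|y_l-y_{l'}\|\le C_{\mathcal S}\,\varepsilon\quad(l,l'\text{ in a window}), \tag{4}$$
where $|\cdot|$ is the Euclidean norm and $M$ depends only on $\mathcal S$.

Determinants of old triples in a short interval are positive integers. So property 2 and the Cauchy–Binet formula give
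$$\det(\xi_a,\xi_b,\xi_c)\ge|N_a\wedge N_b\wedge N_c|.$$
Consider the fixed linear map sending a row of coefficients to its class. It has Jacobian at least one on the span of $N_a,N_b,N_c$, so its inverse there is bounded in terms of $\mathcal S$. Since the periodic parts of the $F_k$ are bounded, this gives $|y_{abc}-\mathrm{id}|\le M$.

If one term of a triple of retained covectors is changed, the difference of the two maps is annihilated by the other two terms. Its $t$-component is at most $2M$. By (2), its norm is at most $CM\varepsilon$. Three such changes give the second bound in (4).

Call a function $\Psi_l$ of class $\chi_l$ *admissible* if it is affine when $l$ is rigid, and if $\|d\Psi_l-\chi_l\|\le2\sigma$ when $l$ is flexible. Choose $\sigma>0$, depending only on $K$, so that:

- each flexible $d\Psi_l$ is a positive combination of its triple;
- any three $\Psi_l$ in a window, divided by the norms of their classes, are uniformly bi-Lipschitz coordinates on $\mathbb R^3$.

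Then $\Phi_l=\Psi_l\circ y_l$ is a draft. It has the following property.

**(I)** If $j$ is flexible and $dy_j$ has rank at least two at a point, then $d\Phi_j$ is nonzero there and independent of every other nonzero $d\Phi_i$ in a window containing $j$.

Indeed, all the differentials lie in a cone containing no line, so $d\Phi_j\ne0$. For $i<j$, the three vectors $d\Phi_i\times dG_a$, with $a$ in the triple of $j$, are forward and not all zero. A positive combination of them is nonzero. The case $i>j$ is symmetric.

### Step 4. Separating the triple points

Call the first $2D$ and the last $2D$ indices of a run *outer*. At each end of a run, take a regular value of the pair of rigid functions $G_a$ whose coordinates are also regular for each function separately. Let $\Gamma$ be a level curve from (L), and let $y$ be the common map at that end.

Since $y\circ\Gamma$ is unbounded, $dy$ is invertible somewhere on some arc $\Gamma[n-1,n]$. Put $p_*=\Gamma(n)$ and $z_*=y(p_*)$.

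We now construct $\Psi_l$ with $\|d\Psi_l-\chi_l\|\le\sigma$, such that the outer functions vanish at their $z_*$. Treat the rigid indices first, then the other outer ones, then the rest. Start each $\Psi_l$ as an affine function.

For flexible $l$, let $Y$ be the set of triple points of earlier surfaces $\{\Psi_i\in\mathbb Z\}$ with indices within $10D$ of $l$ in its run. If $l$ is outer, remove $z_*+\mathbb Z^3$ from $Y$; the rest of $Y$ is at distance at least $c$ from that set. The set $Y$ has at most $C$ points in a unit ball. Nonzero integer vectors have norm at least $c$, because three flexible classes are independent integer covectors of bounded norm.

Split $Y/\mathbb Z^3$ into at most $C$ classes, each uniformly separated. For the $\nu$-th class, add to $\Psi_l$ disjoint periodic bumps of a fixed small radius and of height $0$ or $2c_\nu$, where $c_\nu=c\,10^{-\nu}$. Choose the heights so that $\operatorname{dist}(\Psi_l,\mathbb Z)\ge c_\nu$ on that class. Later classes change the values by less than $c_\nu/2$.

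For small $c$, this respects the derivative bound and the value at $z_*$. It keeps $\{\Psi_l\in\mathbb Z\}$ uniformly away from $Y$.

Define *vertices* $(z_v,A_v)$, modulo $\mathbb Z^3$, as follows. Each end of a run gives a *big* vertex, consisting of $z_*$ and its $2D$ outer indices. Every other triple point of a tight triple of the surfaces $\{\Psi_l\in\mathbb Z\}$ gives an *ordinary* vertex, with that triple as $A_v$.

Condition (c) of Lemma 2 holds, by counting degrees. A tight triple with two rigid indices has determinant $\chi_l(E)=1$, so it occurs only in the big vertex. Moreover:

**(V)** If $l\notin A_v$ is within $6D$ of $A_v$ in its run, then $\{\Psi_l\in\mathbb Z\}$ is at distance at least $c$ from $z_v$.

Otherwise take $l$ and three indices of $A_v$. The three earliest of these four surfaces have a triple point very close to $z_v$, and the last surface passes very close to it. By construction, all four indices are outer and this point is in $z_*+\mathbb Z^3$. Then $v$ is the big vertex and $l\in A_v$, a contradiction.

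It follows that distinct vertices whose index sets are within $D$ in a run are at least $c$ apart.

### Step 5. Good points

We find for each vertex a guide $g_v$ and a good point $p_v$ with three properties:

- The guide contains the rigid functions of $A_v$, up to constants, and $\Phi_l(p_v)=\Psi_l(z_v)$ for these.
- For some flexible $j\in A_v$, the map $y_j$ is constant on the tail of every good point.
- $\|y_j(p_v)-z_v\|\le C_{\mathcal S}\sqrt\varepsilon$.

*Big vertices.* Use the two rigid functions and $p_*$. All functions involved factor through $y$. By (I), regular points of the guide are nondegenerate. They are free exactly when $dy$ is invertible. The assertions follow.

*Ordinary vertices with a rigid index.* Use its function $G_a$ together with one $G_b$ from the triple of a flexible $j\in A_v$. This is a guide, and $y$ is constant on tails, for the same reasons.

The value $\xi_a(z_v)$ is regular for $G_a$, by Step 4 and periodicity. By Sard's theorem on its level surface, complete it to a regular value of the guide arbitrarily close to $(\xi_a,\xi_b)(z_v)$. Take $\Gamma$ from (L). Then $y\circ\Gamma$ lies on a line passing arbitrarily close to $z_v$. By the formulas in Step 1, the direction of this line, normalized by $t=1$, has norm at most $Cs_0\varepsilon\le C\sqrt\varepsilon$.

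By (4), $y\circ\Gamma$ is nonconstant on some $[n-1,n]$ with $|n-t(z_v)|\le2M+3$. This arc has a free point. Take $p_v=\Gamma(n)$.

*Ordinary vertices with flexible indices $i<j<k$.* Use $g_v=(G_a,G_c)$, where $a<b<c$ is the triple of $j$. The three numbers $\det(d\Phi_i,dG_m,d\Phi_k)$, $m=a,b,c$, are nonnegative. At a nondegenerate point that is not free, they all vanish. There $dG_a,dG_b,dG_c$ span the same plane as $d\Phi_i,d\Phi_k$. So $g_v$ is a guide, $y_j$ is constant on tails, and nondegenerate points where $dy_j$ is invertible are free.

A regular point of $g_v$ is nondegenerate provided $d\Phi_i,d\Phi_k\ne0$. Indeed, (I) handles the pairs containing $j$. If $d\Phi_i$ and $d\Phi_k$ were proportional, the factor would be positive by (S1). Then $d\Phi_i\times d\Phi_j$ and $d\Phi_j\times d\Phi_k$ could not both be forward.

If $d\Phi_k(z)=0$, then by (S1) every old function occurring in $y_k$ is critical at $z$. By (S4) it takes an integer value there. So, in a Euclidean ball about $z_v$ whose radius depends only on $\mathcal S$, the map $y_k$ takes at most $C_{\mathcal S}$ values at such points. By (4), their images under $g_v$ lie in at most $C_{\mathcal S}$ disks of radius $C_{\mathcal S}\varepsilon$. The same holds for $i$.

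Choose a regular value of $g_v$ outside these disks and within $C'_{\mathcal S}\varepsilon$ of $(\xi_a,\xi_c)(z_v)$. For small $\eta$, its curve $\Gamma(t)$ stays in a Euclidean ball of radius $C(M+1)$ about $z_v$ while $|t-t(z_v)|\le2M+4$. It is therefore nondegenerate for these times. Choose $n$ and $p_v$ as in the previous case. The line containing $y_j\circ\Gamma$ now has normalized direction of norm at most $C\varepsilon$, which gives the required estimate.

### Step 6. Moving the triple points to the tails

Let $\beta_v$ be a periodic bump function equal to one on a ball of fixed small radius about $z_v$, supported in the doubled ball and its translates, with $\|d\beta_v\|\le C$.

As parameters take numbers $s_l$ near zero and points $q_v$ near $p_v$ in its $t$-slice, subject to
$$\Phi_l(q_v)+s_l=\Psi_l(z_v)\qquad\text{for rigid }l\in A_v.$$
These constraints define a manifold, because the rigid functions of $A_v$ have independent differentials on the slice. Put
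$$\widetilde\Psi_l=\Psi_l+s_l+\sum_{v:\,l\in A_v}\big(\Psi_l(z_v)-s_l-\Phi_l(q_v)\big)\beta_v,\qquad\widetilde\Phi_l=\widetilde\Psi_l\circ y_l. \tag{5}$$
For rigid $l$ the sum vanishes. Otherwise its coefficients are at most $C_{\mathcal S}\sqrt\varepsilon$, by Step 5 and (4), and its bumps have disjoint supports. So the $\widetilde\Psi_l$ are admissible, and $\widetilde\Phi$ is a draft.

Let $I_v=I(q_v)$. Near $I_v$, each $\widetilde\Phi_l$ with $l\in A_v$ differs from $\Phi_l$ by a constant. On $I_v$ it equals the integer $\Psi_l(z_v)$. This is (a).

To get (d), replace $q_v$ in (5) by a free point of its level arc near the start of $I_v$. The constraints persist, since the rigid functions are constant on that arc.

For (b), take a near pair $l,l'$ not contained in $A_v$. Suppose first that one of them is within $4D$ of $A_v$ in its run. By (V), (4) and Step 5, an index of the pair outside $A_v$ has a surface that misses $I_v$.

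Otherwise consider
$$z\mapsto\big(\widetilde\Phi_l(z),\ \widetilde\Phi_{l'}(z),\ g_v(z)-g_v(q_v)\big).$$
This is a submersion in the parameters, for two reasons.

- At a given $z$, the bump of at most one vertex $v'$ contributes to the first two coordinates. Vary $s_l,s_{l'}$ freely, and move $q_{v'}$ to keep that bump's coefficients in these two coordinates fixed. Pairwise independence permits this. The remaining parameters restore the constraints. Thus the first two coordinates vary freely.
- Moving $q_v$ varies the last two coordinates freely. Restoring the constraints affects only the rigid indices of $A_v$ and the vertices containing them. None of these involves $l$ or $l'$, so the first two coordinates stay fixed.

By (T), condition (b) holds for almost every parameter. If $I_v$ met another $I_{v'}$, then (b) would force $A_v$ and $A_{v'}$ to share indices. This contradicts the separation of their vertices. Lemma 2 now proves Proposition 3. ∎

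**Sufficiency in Theorem B.** Fix $\Delta\subset\operatorname{int}K$. Steps 1 and 2 produce a frame. Its linear functions form a system, with $B=\mathbb T^3$ and $X=(x_0,1)$ for any $x_0\in\Delta$. Iterate Proposition 3 and apply Proposition 1. ∎

**Proof of Theorem C.** Smooth positively curved bodies with no rational boundary point are dense, since almost every translate of a smooth curve avoids $\mathbb Q^2$. Their frames have no marked vertices. By compactness, such a frame remains a frame, with the same overlap, for all nearby convex bodies.

Play the Banach–Mazur game on the space of convex bodies. In the opponent's $n$-th open set choose such a body $K_n$. At the first move, fix $\Delta$ and an initial system as above. At every move, use Proposition 3 to refine the previous system to one of size $2^{-n}$, with polygon within $2^{-n}$ of $K_n$. Reply with a neighborhood of $K_n$, of diameter at most $2^{-n}$, on which the new frame remains a frame.

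Any body in all these neighborhoods contains the polygons and is their limit. By Proposition 1 it is a rotation set. The strategy is winning, so rotation sets are residual. ∎

## 6. Proof of Theorem D

We use three published results. Assume that $\rho(f)$ has interior.

- If $w\in\mathbb Z^2$ and $w/q\in\operatorname{int}\rho(f)$, then $f^q(z)=z+w$ for some $z$ [F].
- The distance from $f^n(z)-z$ to $n\rho(f)$ is uniformly bounded for $n\ge1$ [LT].
- There is a $\mathbb Z^2$-equivariant isotopy from the identity to $f$, with fixed set $\mathrm{Sing}$, and a periodic oriented foliation of $\mathbb R^2\setminus\mathrm{Sing}$, such that every trajectory there is homotopic, with fixed endpoints, to a positively transverse path [BCL, LC]. If $z'$ is close to $z\notin\mathrm{Sing}$, the transverse trajectory from $f^{-1}(z')$ to $f(z')$ meets the leaf through $z$ [LT].

A point with two supporting lines has one of rational slope. So suppose that some rational boundary point has a unique supporting line, of irrational slope. After passing to a power and changing the lift, the point is $0$. Choose orthonormal coordinates $(a,b)$, horizontal and vertical, with $\rho(f)\subset\{b\le0\}$.

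Uniqueness of the supporting line implies that every integer vector $w$ with $b(w)<0$ has $w/q\in\operatorname{int}\rho(f)$ for large $q$. So $w$ is the displacement of a periodic orbit. Also, $b(f^nz)\le b(z)+L$ for some $L$ and all $n\ge0$.

**Step 1. A height function.** The closure of $\bigcup_{n\ge0}f^n\{b<r\}$ is connected and forward invariant. Let $V_r$ be the component of its complement containing $\{b>r+L\}$, and let $W_r=\mathbb R^2\setminus V_r$. Then $W_r$ is connected, $V_r$ is simply connected, and
$$f(W_r)\subset W_r,\qquad f^{-1}(V_r)\subset V_r.$$
The function $u(z)=\sup\{r:z\in V_r\}$ satisfies
$$b-L\le u\le b,\qquad u\circ f\le u,\qquad u(z+g)=u(z)+b(g)\quad(g\in\mathbb Z^2).$$

**Step 2. Short connections.** There are $k$ and $R$ such that, for every $r$:

- each point of $f^k(W_r)$ is joined to $\{b\le r\}$ by a continuum in $W_r$ of diameter at most $R$;
- each point of $f^{-k}(V_r)$ is joined to $\{b>r+L\}$ by a path in $V_r$ of diameter at most $R$.

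Choose $k$ and $z_0$ with $b(f^kz_0)<b(z_0)-L-4$, and put $m=\sup|f^k-\mathrm{id}|$. Let $\Lambda\subset W_r$ be a continuum whose image $f^k(\Lambda)$ misses $\{b\le r\}$. That image lies in the strip $r\le b\le r+L$.

For any $a_0$, take an integer translate of $z_0$ within distance one of $(a_0,r+L+2)$. The upward ray from it misses $\Lambda$. Its image under $f^k$ crosses the strip within $|a-a_0|\le m+1$ and misses $f^k(\Lambda)$. So $f^k(\Lambda)$ has horizontal width at most $2m+2$, and $\operatorname{diam}\Lambda\le4m+2+L$.

Since $W_r$ is closed, connected and unbounded, each of its points lies in a continuum in $W_r$ whose diameter is larger than this but uniformly bounded. The image of that continuum gives the first assertion. The second follows in the same way, using paths, $f^{-k}$ and downward rays.

**Step 3. Height determines the side of passage.** Say that an orbit segment $z_0,\dots,z_N$ has *level in* a closed interval $J$ if $u\in J$ along the orbit from $f^{-k}z_0$ to $f^kz_N$. Let $s\in\mathrm{Sing}$. Suppose that $z_0,z_N$ lie on opposite sides of $s$, at horizontal distance greater than $R$.

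We claim that the trajectory passes above $s$ if $u(s)<\min J$, and below $s$ if $u(s)>\max J$. Here *above* means homotopic in $\mathbb R^2\setminus\{s\}$, with fixed endpoints, to a path missing the downward ray from $s$. *Below* is defined symmetrically.

In the first case take $u(s)<r<\min J$, and a branch $\vartheta$ of $\arg(z-s)$ on $V_r$. For $z\in f^{-N}(V_r)$, the change of argument along the trajectory to $f^Nz$ equals $\vartheta(f^Nz)-\vartheta(z)$. Indeed, the difference is continuous, lies in $2\pi\mathbb Z$, and vanishes for $z$ high enough. By Step 2, the points $z_0,z_N$ are joined in $V_r$ by a path missing the downward ray. This proves the first case.

In the second case take $\max J<r<u(s)$. A ray from $s$ to infinity inside $V_r$ gives a branch of the argument on $W_r$. The same reasoning applies on the connected set $W_r$.

**Step 4. Long segments and finitely many leaves.** Let $J\subset[0,1]$ be a nondegenerate closed interval. Take $w\in\mathbb Z^2$ with $b(w)<0$ very close to zero. Then $|a(w)|$ is large, and we may choose its sign. Take $z$ with $f^qz=z+w$ and $q\ge k$.

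Every sufficiently long horizontal rectangle of height $|J|/3$ contains a lattice point. So some integer translate of the segment from $z$ to $z+w$ has level in $J$, and has its ends as far as we wish on opposite sides of $\{a=0\}$. Call such segments *long*.

All trajectories with level in $[0,1]$ lie in one horizontal strip. Choose a compact path crossing this strip and missing $\mathrm{Sing}$, for example part of a downward periodic trajectory. The points whose one-step trajectories meet this path form a compact set disjoint from $\mathrm{Sing}$. Hence there are finitely many leaves $\phi_1,\dots,\phi_n$ such that the transverse trajectory of every sufficiently long segment meets one of them.

**Step 5. Leaves are bounded.** Apply Step 4 with $n+1$ disjoint intervals and a single periodic orbit. Two translates of its segment meet the same leaf. So one period of its transverse trajectory meets leaves $\phi$ and $\phi+g$, where $|b(g)|>2|b(w)|$ if $b(w)$ is close enough to zero.

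There are then transverse paths from $\phi$ to $\phi+g+2w$, and from $\phi+g$ to $\phi+2w$. They close up to transverse loops on the torus, of classes $2w\pm g$. One of these classes has $b>0$. Every integer vector with $b<0$ is also the class of a transverse loop, so these classes positively span the plane.

A leaf crosses the lifts of a transverse loop of class $w'$ always in the same direction. So $\det(w',\cdot)$ is monotone along leaves, up to a bounded error, with the same sense for every $w'$. It follows that leaves are bounded; compare [LT].

**Step 6. The contradiction.** By the Poincaré–Bendixson theorem, the $\omega$-limit set of $\phi_i$ either contains a singular point or is a closed leaf surrounding one. Call this point $s_i^+$. Define $s_i^-$ similarly from the $\alpha$-limit set.

Let $\gamma$ be the full transverse trajectory of a lifted periodic orbit with nonzero displacement. It is a proper path. Its dual function, defined by algebraic intersection numbers, is locally bounded and changes in the same sense at each crossing of a leaf. So $\gamma$ meets $\phi_i$ only finitely often, and meets no closed leaf. It therefore misses the limit sets of $\phi_i$ and the disks bounded by closed leaves.

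Consequently, for a long segment of $\gamma$, the algebraic intersection number with a path from $s_i^-$ to $s_i^+$ running along $\phi_i$ equals the number of crossings of $\phi_i$. With the appropriate sign convention, it is nonnegative.

Choose $J\subset[0,1]$ avoiding all the values $u(s_i^\pm)$. A long segment with level in $J$, going from left to right, crosses some $\phi_i$. Its intersection number is positive, so it passes above one of $s_i^\pm$ and below the other. By Step 3, a long segment with level in $J$ going from right to left passes on the same sides of these two points. Its intersection number is negative, a contradiction. ∎
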